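\documentclass[12pt,a4paper,leqno]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SB}{\mathbb{S}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\SG}{\mathfrak{S}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\title{\bf A de Rham theorem for regular forms\\ on real algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

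\begin{document}
\maketitle

\begin{abstract}
We prove that every real cohomology class of positive degree on a compact
nonsingular real algebraic variety $X$ is represented by a closed regular
differential form. Rational classes are represented, up to a power of
$2\pi i$, by logarithmic forms whose poles cancel along $X$. It follows that
all rational classes of positive degree extend to one affine complexification
of $X$. For every $n\geq1$ we also determine, up to finite index, the image in
topological K-theory of the group $K_n$ of the ring of complex-valued regular
functions on $X$.
\end{abstract}

\section{Introduction and main results}\label{sec-1}

By a theorem of Grothendieck \cite{Gro}, the cohomology of a smooth complex
affine variety is computed by algebraic differential forms. This paper deals
with the corresponding existence problem in real algebraic geometry: which
cohomology classes of a compact nonsingular real algebraic variety contain a
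closed regular form? For cycles, vector bundles and maps into spheres, the
answers to such questions depend strongly on the algebraic structure,
cf.~\cite{Ban,BBK,BCR,BK}. We show that for forms of positive degree there is
no obstruction at all. The proofs of the theorems below occupy
Section~\ref{sec-2}.

By a \emph{real algebraic variety} we mean an affine one in the sense of
\cite{BCR}, and we identify it with an algebraic subset $X$ of some $\R^N$. A
\emph{regular function} on $X$ is a quotient of two polynomials whose
denominator has no zero on $X$. The ring of complex-valued regular functions
is denoted by $\RC(X,\C)$. If $X$ is nonsingular, a \emph{regular $k$-form} on
$X$ is a finite sum of forms $f_0\,df_1\wedge\dots\wedge df_k$, where the $f_j$
are real-valued regular functions. Compactness and cohomology always refer to
the Euclidean topology.

For $X$ compact and nonsingular, standard constructions give closed regular
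forms in three situations. In the top degree every form is closed, and the
Weierstrass approximation theorem suffices. In an odd degree $k$, the forms
$\operatorname{tr}(g^{-1}dg)^k$ with $g\colon X\to\GL_r(\C)$ span the complex
cohomology, and $g$ can be taken to be polynomial. Finally, Grothendieck's
theorem applies to the classes that come from a nonsingular projective
complexification of $X$. These form a subgroup which is often small, and which
serves as a source of obstructions in \cite{Oza,Ban}.

The problem therefore lies in the even degrees. To use Chern--Weil forms one
needs algebraic vector bundles, and to pull back the volume form of an
even-dimensional sphere one needs regular maps into it. In general neither is
available, even after the class is replaced by a multiple, cf.~\cite{BBK} and
\cite[Chapters~12 and~13]{BCR}. To our knowledge, the problem has not been
answered even in degree $2$. We solve it in all degrees.

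\begin{theorem}\label{th-1-1}
Let $X$ be a compact nonsingular real algebraic variety and let $k$ be a
positive integer. Every class in $H^k(X;\R)$ is represented by a closed
regular $k$-form. Moreover, every closed $\CC^\infty$ $k$-form on $X$ can be
approximated, in the $\CC^\infty$ topology, by closed regular forms in its own
cohomology class.
\end{theorem}

The assumption $k\geq1$ is needed, since an irreducible variety may be
disconnected. One also cannot ask that the complex of regular forms compute
$H^*(X;\R)$. Indeed, if $f$ is a positive regular function that is not locally
constant, then $df/f$ is exact but has no regular primitive.

Here is a first application.

\begin{corollary}\label{cor-1-2}
Let $X$ be a compact nonsingular real algebraic variety. For every symplectic
form $\alpha$ on $X$, there exist a regular symplectic form $\omega$ and a
diffeomorphism $\psi$ of $X$, isotopic to the identity, with
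$\psi^*\omega=\alpha$.
\end{corollary}

\begin{proof}
By Theorem~\ref{th-1-1}, there is a closed regular form $\omega$, cohomologous
to $\alpha$, such that all the forms $(1-t)\alpha+t\omega$, $0\leq t\leq1$,
are nondegenerate. Moser's theorem \cite{Mos} provides $\psi$.
\end{proof}

Theorem~\ref{th-1-1} is deduced from a more precise statement, in which
nonsingularity plays no role. We say that a rational form on $\R^N$ \emph{has
no pole} on a set $Y$ if its coefficients can be written with denominators
that have no zero on $Y$.

\begin{theorem}\label{th-1-3}
Let $Y$ be a compact semialgebraic subset of $\R^N$ and let $u$ be a class in
$H^k(Y;\Q)$, where $k\geq1$. There exist rational numbers $c_j$ and nonzero
rational functions $f_{jl}$ in $\Q(i)(x_1,\dots,x_N)$ such that the closed form
\[
\omega=\sum_j c_j\,\frac{df_{j1}}{f_{j1}}\wedge\dots\wedge
\frac{df_{jk}}{f_{jk}}
\]
has no pole on $Y$ and its class in $H^k(Y;\C)$ is $(2\pi i)^ku$.
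\end{theorem}

The individual summands usually do have poles on $Y$. This cannot be avoided
unless $u$ is a sum of products of classes of degree $1$.

As a consequence, the obstructions coming from projective complexifications
have no affine counterpart in rational cohomology.

\begin{corollary}\label{cor-1-4}
Let $X\subseteq\R^N$ be a compact, possibly singular, algebraic set and let
$V$ be its Zariski closure in $\C^N$. There exists a real polynomial $p$,
positive on $X$, such that the restriction homomorphism
\[
H^k(V\setminus p^{-1}(0);\Q)\to H^k(X;\Q)
\]
is surjective for every positive integer $k$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th-1-3} to a basis of $\bigoplus_{k\geq1}H^k(X;\Q)$. Let
$q$ be a common denominator of the resulting forms with no zero on $X$, and
set $p=q\bar q$, where the bar conjugates the coefficients. The forms are
closed and holomorphic on $\C^N\setminus p^{-1}(0)$. Hence restriction from
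this set to $X$ is surjective in positive degrees with complex coefficients,
and so also with rational ones. It factors through $V\setminus p^{-1}(0)$.
\end{proof}

Our method applies to higher K-theory as well. For $X$ compact, there is a
comparison homomorphism
\[
\gamma_n\colon K_n(\RC(X,\C))\to K^{-n}(X)
\]
from algebraic to complex topological K-theory, cf.~\cite{Ros}. The image of
$\gamma_0$ is a delicate invariant of the algebraic structure \cite{BBK}. On
the other hand, $\gamma_1$ is surjective by the Weierstrass theorem. For
commutative Banach algebras, the image of $K_2$ was determined by Milnor
\cite[\S7]{Mil}. Consider the Chern character
\[
\ch\colon K^{-n}(X)\to\bigoplus_{k\equiv n\ (\mathrm{mod}\ 2)}H^k(X;\Q),
\]
and let $K^{-n}_{\geq n}(X)$ be the subgroup of the elements whose Chern
character vanishes in all degrees less than $n$.

\begin{theorem}\label{th-1-5}
Let $X$ be a compact nonsingular real algebraic variety. For every positive
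integer $n$, the image of $\gamma_n$ is a subgroup of finite index in
$K^{-n}_{\geq n}(X)$.
\end{theorem}

Thus, for $n\geq1$, the rank of the image of $\gamma_n$ is the sum of Betti
numbers $b_n(X)+b_{n+2}(X)+\cdots$, whatever the algebraic structure. That the
image lies in $K^{-n}_{\geq n}(X)$ is a consequence of Karoubi's work
\cite{Kar}. The new assertion is the finiteness of the index.

All these results come from Theorem~\ref{th-2-6}, which shows that cohomology
classes are induced by continuous maps into complements of complex
hypersurfaces. Such maps can always be approximated by polynomial ones. We
reduce the problem to spherical classes by a theorem of Serre \cite{Ser}, a
technique used by Kucharz and Kurdyka \cite{KK} for stratified-algebraic vector
bundles. In even degrees, Serre's theorem requires a bound on the dimension.
We remove that bound by adjoining the roots of a polynomial with continuous
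coefficients (Lemma~\ref{lem-2-4}). In Section~\ref{sec-3} we show that
Corollary~\ref{cor-1-4} fails with coefficients in $\Z/2$. We do not settle
the case of integer coefficients, nor that of noncompact varieties.

\begin{notation}
Compact spaces are assumed to be metrizable and nonempty, and we use \v{C}ech
cohomology. For $d\geq1$, we write $s_d$ for the standard generator of
$H^d(\SB^d;\Z)$, and also for the corresponding class on
$\R^{d+1}\setminus\{0\}$. A class is \emph{spherical} if it equals $h^*s_d$
for a continuous map $h$ into $\SB^d$. Integral and rational classes keep their
names when regarded as complex classes.
\end{notation}

\section{Spherical classes and splitting spaces}\label{sec-2}

We first set up a language that covers forms and K-theory at the same time.
Let $\TC$ be the category whose objects are the sets
\[
T=\{w\in\C^M\mid q(w)\neq0\},\qquad 0\neq q\in\Q[w_1,\dots,w_M].
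\]
We put $\OC(T)=\Q[w,1/q]$. A morphism $T\to T'$ is a map with components in
$\OC(T)$ and with Zariski dense image.

Let $F$ be a contravariant functor from $\TC$ to $\Q$-vector spaces, equipped
with natural $\Q$-linear maps
\[
\rho\colon F(T)\to H^*(T;\C).
\]
For a compact space $Y$, denote by $H_F(Y)$ the set of all classes
$\varphi^*\rho(y)$, where $T$ is in $\TC$, $y$ is in $F(T)$, and
$\varphi\colon Y\to T$ is continuous. Using products $T\times T'$ and their
projections, one sees that $H_F(Y)$ is a $\Q$-subspace of $H^*(Y;\C)$. These
subspaces are preserved by pullback along continuous maps.

For integers $D\geq1$ and $L\geq0$, consider the map
\[
\sigma\colon\C^D\times\C^L\to\C^D\times\C^L,\qquad
\sigma(z,c)=(\sigma_1(z),\dots,\sigma_D(z),c),
\]
where the $\sigma_j$ are the elementary symmetric polynomials. The symmetric
group $\SG_D$ acts on the source by permuting $z_1,\dots,z_D$. Given a
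positive integer $k$, we call $F$ \emph{$k$-admissible} if it satisfies the
following two conditions.
\begin{itemize}
\item[(A)] For all $D$ and $L$, every object $S\subseteq\C^D\times\C^L$ of
$\TC$ and every $y$ in $F(\sigma^{-1}(S))$, there exists $y_0$ in $F(S)$ with
\[
\sigma^*y_0=\sum_{g\in\SG_D}g^*y.
\]
\item[(B)] The space $H_F((\SB^1)^k)$ contains a generator of
$H^k((\SB^1)^k;\Z)$.
\end{itemize}

Let $Y$ be a compact space and let
\[
P(x,t)=t^D-a_1(x)t^{D-1}+\dots+(-1)^Da_D(x)
\]
be a monic polynomial whose coefficients are continuous complex functions on
$Y$. Its \emph{splitting space} is
\[
Y_P=\{(x,z)\in Y\times\C^D\mid P(x,t)=(t-z_1)\cdots(t-z_D)\}.
\]
This space is compact, and the projection $\pi\colon Y_P\to Y$ identifies $Y$
with $Y_P/\SG_D$. Consequently,
\begin{equation}\label{eq-1}
\pi^*\colon H^*(Y;\C)\to H^*(Y_P;\C)\quad\text{is injective,}
\end{equation}
cf.~\cite[Theorem~III.7.2]{Bre}.

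\begin{lemma}\label{lem-2-1}
Every continuous function $f\colon Y_P\to\C$ is a uniform limit of finite sums
$\sum_\alpha c_\alpha(x)z^\alpha$, where the $c_\alpha$ are continuous
functions on $Y$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. For each $x$ in $Y$, choose a polynomial $p_x(z)$ that
agrees with $f$ on the finite set $\pi^{-1}(x)$. Since $\pi$ is a closed map,
$|f-p_x|<\varepsilon$ over some open neighborhood $U_x$ of $x$. Choose a
finite subcover $U_{x_1},\dots,U_{x_r}$ and a subordinate partition of unity
$\chi_1,\dots,\chi_r$. Then $\sum_j\chi_j(x)p_{x_j}(z)$ is within
$\varepsilon$ of $f$.
\end{proof}

This allows us to descend from splitting spaces.

\begin{lemma}\label{lem-2-2}
Assume that $F$ satisfies {\rm(A)}, and let $u$ be in $H^*(Y;\C)$. If $\pi^*u$
is in $H_F(Y_P)$, then $u$ is in $H_F(Y)$.
\end{lemma}

\begin{proof}
Write $\pi^*u=\varphi^*\rho(y)$, where $T=\{q\neq0\}\subseteq\C^M$, $y$ is in
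$F(T)$, and $\varphi\colon Y_P\to T$ is continuous. As $T$ is open, any map
sufficiently close to $\varphi$ has values in $T$ and is homotopic to
$\varphi$ in $T$. By Lemma~\ref{lem-2-1}, we may therefore assume that
\[
\varphi(x,z)=\sum_{|\alpha|\leq d}c_\alpha(x)z^\alpha,
\qquad c_\alpha\colon Y\to\C^M.
\]
Regard the components of the vectors $c_\alpha$ as independent coordinates $c$
on a space $\C^L$, and define
\[
\Phi\colon\C^D\times\C^L\to\C^M,\qquad
\Phi(z,c)=\sum_{|\alpha|\leq d}c_\alpha z^\alpha.
\]
This is a surjective polynomial map defined over $\Q$. The nonzero polynomial
$\prod_g g^*(q\circ\Phi)$ is symmetric in $z$, so it equals $Q\circ\sigma$ for
a polynomial $Q$ with rational coefficients. Set $S=\{Q\neq0\}$ and
$S'=\sigma^{-1}(S)$. Then $\Phi$ restricts to a morphism $S'\to T$.

Consider the continuous maps
\[
\psi'(x,z)=(z,c(x)),\qquad \psi(x)=(a_1(x),\dots,a_D(x),c(x))
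\]
on $Y_P$ and $Y$, respectively. The map $\psi'$ is $\SG_D$-equivariant, and
\[
\Phi\circ\psi'=\varphi,\qquad \sigma\circ\psi'=\psi\circ\pi.
\]
Since $q\circ\varphi$ has no zero, it follows that $\psi'(Y_P)\subseteq S'$
and $\psi(Y)\subseteq S$. By (A), there is $y_0$ in $F(S)$ with
$\sigma^*y_0=\sum_g g^*\Phi^*y$. We obtain
\[
\pi^*\psi^*\rho(y_0)=\psi'^*\rho(\sigma^*y_0)
=\sum_g g^*\varphi^*\rho(y)=\sum_g g^*\pi^*u=D!\,\pi^*u.
\]
In view of \eqref{eq-1}, $u=\psi^*\rho(y_0/D!)$.
\end{proof}

Quadratic polynomials are enough to pass from the torus to the sphere.

\begin{lemma}\label{lem-2-3}
If $F$ is $k$-admissible, then every spherical class of degree $k$ on a
compact space $Y$ is in $H_F(Y)$.
\end{lemma}

\begin{proof}
We only have to show that $s_k$ is in $H_F(\SB^k)$. For $k=1$ this is (B), so
let $k\geq2$. Embed
\[
W=[0,1]\times(\SB^1)^{k-1}
\]
smoothly in $\SB^k$, and denote its coordinates by
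$(r,\theta_1,\dots,\theta_{k-1})$, where $\SB^1\subseteq\C$. The interior $O$
of $W$ is an open subset of $\SB^k$. By means of $r\mapsto e^{2\pi ir}$, we
also regard $O$ as an open subset of $(\SB^1)^k$. Let $o$ be the generator of
$H^k_c(O;\Z)$ whose extension by zero to $\SB^k$ is $s_k$. Its extension by
zero to $(\SB^1)^k$ is a generator $v$ of $H^k((\SB^1)^k;\Z)$.

Extend $2\theta_j+(2\theta_j)^{-1}$ to a continuous function
$w_j\colon\SB^k\to\C$, and set
\[
Z=\{(x,z)\in\SB^k\times\C^{k-1}\mid z_j^2-w_j(x)z_j+1=0
\text{ for }1\leq j\leq k-1\}.
\]
The functions $z_j$ have no zero on $Z$, and the other root of the $j$th
equation is $1/z_j$. Thus the projection $\pi\colon Z\to\SB^k$ is a composite
of $k-1$ projections of splitting spaces. The set $\pi^{-1}(W)$ is the
disjoint union of copies $W_\varepsilon$ of $W$, indexed by
$\varepsilon\in\{1,-1\}^{k-1}$, on which $z_j=(2\theta_j)^{\varepsilon_j}$.
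The corresponding copies $O_\varepsilon$ of $O$ are open in $Z$.

Let $\tau_\varepsilon\colon Z\to\SB^1$ be the continuous map equal to
$e^{2\pi ir}$ on $W_\varepsilon$ and to $1$ outside $O_\varepsilon$, and put
\[
\psi_\varepsilon=\bigl(\tau_\varepsilon,(z_1/|z_1|)^{\varepsilon_1},\dots,
(z_{k-1}/|z_{k-1}|)^{\varepsilon_{k-1}}\bigr)\colon Z\to(\SB^1)^k.
\]
Then $\psi_\varepsilon^{-1}(O)=O_\varepsilon$, and $\psi_\varepsilon$ and
$\pi$ induce the same homeomorphism $O_\varepsilon\to O$. By naturality of
extension by zero,
\[
\pi^*s_k=\sum_\varepsilon\psi_\varepsilon^*v.
\]
This class is in $H_F(Z)$ by (B). It remains to apply Lemma~\ref{lem-2-2}
$k-1$ times.
\end{proof}

The next lemma is the key to the even degrees. Its first step, approximation
by Laurent polynomials along a circle, is familiar from the proof of Bott
periodicity by Atiyah and Bott \cite{AB}. For a space $Y$ and a class
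\[
w=u\times s_1+u'\times1\quad\text{in }H^{d+1}(Y\times\SB^1;\Z),
\]
we write $I(w)=u$. The homomorphism $I$ is natural in $Y$.

\begin{lemma}\label{lem-2-4}
Let $Y$ be a compact space, $m$ a positive integer, and
$h\colon Y\times\SB^1\to\SB^{2m+1}$ a continuous map. Set
$u=I(h^*s_{2m+1})$. There exists a splitting space $\pi\colon Y_P\to Y$ such
that $\pi^*u$ is a sum of spherical classes in $H^{2m}(Y_P;\Z)$.
\end{lemma}

\begin{proof}
Write $s=s_{2m+1}$ and regard $h$ as a map
\[
h=(f,G)\colon Y\times\SB^1\to(\C\times\C^m)\setminus\{0\}
\]
with $|h|=1$. Let $t$ be the complex coordinate on $\SB^1$. The argument has
three steps.

\smallskip
\emph{Step 1. We replace $f$ by a monic polynomial.}
By the Stone--Weierstrass theorem, there are integers $r\geq0$, $D\geq1$ and
continuous functions $c_j$ on $Y$ with
\[
\Bigl|f(x,t)-t^{-r}\sum_{j=0}^{D-1}c_j(x)t^j\Bigr|<\frac14
\quad\text{on }Y\times\SB^1.
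\]
Set $P(x,t)=t^D+4\sum_jc_j(x)t^j$. Then $|f-t^{-r}P/4|<1/2$, so $h$ is
homotopic to $(t^{-r}P/4,G)$ in $\C^{m+1}\setminus\{0\}$. Consider
\[
\mu\colon\SB^1\times(\C^{m+1}\setminus\{0\})\to\C^{m+1}\setminus\{0\},
\qquad\mu(t,p,b)=(4t^rp,b).
\]
As $m\geq1$, the integral cohomology of the source in degree $2m+1$ is
generated by $1\times s$. Restriction to $t=1$ shows that $\mu^*s=1\times s$.
Hence
\begin{equation}\label{eq-2}
h^*s=(P,G)^*s.
\end{equation}

\smallskip
\emph{Step 2. We separate the linear factors.}
In $\C^D\times\C^m$, with coordinates $(p_1,\dots,p_D,b)$, consider the linear
subspaces $\Lambda_j=\{p_j=0,\ b=0\}$ of codimension $m+1$. Let $\Omega$ be
the complement of their union. By Alexander duality, $H^{2m+1}(\Omega;\Z)$ is
the top Borel--Moore homology group of this union. It is thus isomorphic to
$\Z^D$, by evaluation on small spheres linking the $\Lambda_j$ at general
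points. Therefore
\[
(p_1\cdots p_D,b)^*s=\sum_{j=1}^D(p_j,b)^*s\quad\text{on }\Omega,
\]
because both sides take the value $1$ on each of these spheres. Pull this
equality back by the map
\[
(t-z_1,\dots,t-z_D,G)\colon Y_P\times\SB^1\to\Omega
\]
and apply $I$. Together with \eqref{eq-2}, this gives
\begin{equation}\label{eq-3}
\pi^*u=\sum_{j=1}^D I\bigl((t-z_j,G)^*s\bigr).
\end{equation}

\smallskip
\emph{Step 3. Each summand in \eqref{eq-3} is spherical.}
Extend $G$ continuously to $Y\times\C$. The maps
\[
\bigl(t-z_j,\ G(x,(1-\lambda)t+\lambda z_j)\bigr),\qquad0\leq\lambda\leq1,
\]
have no zero on $Y_P\times\SB^1$. Indeed, where the first entry vanishes, the
second equals $G(x,t)$, which is nonzero since $P(x,t)=0$. So we may replace
$(t-z_j,G)$ by $(t-z_j,b_j)$, where $b_j(x,z)=G(x,z_j)$ does not depend on
$t$. The pair $(z_j,b_j)$ maps $Y_P$ into
\[
E=(\C\times\C^m)\setminus(\SB^1\times\{0\}).
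\]
Define $e\colon E\times\SB^1\to\C^{m+1}\setminus\{0\}$ by
$e(\zeta,b,t)=(t-\zeta,b)$. By naturality of $I$, the $j$th summand in
\eqref{eq-3} is the pullback of $I(e^*s)\in H^{2m}(E;\Z)$ by $(z_j,b_j)$.

Adding the point at infinity to $E$, we get the complement $E'$ of a round
circle in $\SB^{2m+2}$. The space $E'$ is homotopy equivalent to $\SB^{2m}$,
and the restriction $H^{2m}(E';\Z)\to H^{2m}(E;\Z)$ is an isomorphism. Thus
every class in $H^{2m}(E;\Z)$ is spherical, and so are its pullbacks.
\end{proof}

We need Serre's theorem only for odd-dimensional spheres, where it holds with
no restriction on the dimension of the source.

\begin{proposition}[{\cite[Chapter~V, Proposition~2]{Ser}}]\label{prop-2-5}
Let $Y$ be a compact polyhedron and let $d$ be an odd positive integer. Every
class in $H^d(Y;\Z)$ becomes spherical after multiplication by a suitable
nonzero integer.
\end{proposition}

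Combining these facts, we arrive at the main result of this section.

\begin{theorem}\label{th-2-6}
Let $k$ be a positive integer and let $F$ be $k$-admissible. Then
\[
H^k(Y;\Q)\subseteq H_F(Y)
\]
for every compact polyhedron $Y$.
\end{theorem}

\begin{proof}
Since $H_F(Y)$ is a $\Q$-vector space, it is enough to show that for each $u$
in $H^k(Y;\Z)$ it contains $au$ for some integer $a\neq0$. For $k$ odd, this
follows from Proposition~\ref{prop-2-5} and Lemma~\ref{lem-2-3}.

Let $k=2m$. Proposition~\ref{prop-2-5}, applied to $Y\times\SB^1$, gives an
integer $a\neq0$ and a continuous map $h\colon Y\times\SB^1\to\SB^{2m+1}$ with
$h^*s_{2m+1}=au\times s_1$. By Lemma~\ref{lem-2-4}, the pullback of $au$ to
some splitting space $Y_P$ is a sum of spherical classes. It is in $H_F(Y_P)$
by Lemma~\ref{lem-2-3}. Hence $au$ is in $H_F(Y)$ by Lemma~\ref{lem-2-2}.
\end{proof}

We now construct two admissible functors. For $T\subseteq\C^M$ in $\TC$, let
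$\Omega^k_{\log}(T)$ consist of the $k$-forms with coefficients in $\OC(T)$
that are $\Q$-linear combinations of rational forms
\[
\dlog f_1\wedge\dots\wedge\dlog f_k,\qquad f_j\in\Q(w_1,\dots,w_M)^\times,
\]
where $\dlog f=df/f$. The $f_j$ may have zeros and poles in $T$. Since the
morphisms of $\TC$ are dominant, $\Omega^k_{\log}$ is a functor. Each of its
elements $\omega$ is a closed holomorphic form on $T$, and we set
$\rho(\omega)=(2\pi i)^{-k}[\omega]$.

\begin{lemma}\label{lem-2-7}
The functor $\Omega^k_{\log}$ is $k$-admissible.
\end{lemma}

\begin{proof}
For (B), take the form $\dlog w_1\wedge\dots\wedge\dlog w_k$ on
$(\C\setminus\{0\})^k$.

For (A), let $S=\{Q\neq0\}$ and $S'=\sigma^{-1}(S)$, and let $\eta$ be in
$\Omega^k_{\log}(S')$. After multiplication by a power of $Q\circ\sigma$, the
form $\sum_g g^*\eta$ becomes an $\SG_D$-invariant polynomial form. Solomon's
theorem \cite{Sol} states that, in characteristic zero, the polynomial forms
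invariant under a finite reflection group are generated by the basic
invariants and their differentials. Consequently,
\[
\sum_g g^*\eta=\sigma^*\eta_0
\]
for some form $\eta_0$ with coefficients in $\OC(S)$.

Let $E\subseteq E'$ be the fraction fields of $\OC(S)\subseteq\OC(S')$. This
is a Galois extension with group $\SG_D$. We have $\eta=\dlog\alpha$ for an
element $\alpha$ of the rationalized Milnor K-group $K^M_k(E')\otimes\Q$. Its
norm $N\alpha\in K^M_k(E)\otimes\Q$ has image $\sum_g g^*\alpha$ in
$K^M_k(E')\otimes\Q$, cf.~\cite[Section~7.3]{GS}. Hence
$\sigma^*(\dlog N\alpha)=\sigma^*\eta_0$. Since $\sigma^*$ is injective on
rational forms, $\eta_0=\dlog N\alpha$ is in $\Omega^k_{\log}(S)$.
\end{proof}

\begin{remark}\label{rem-2-8}
The cancellation of poles can be seen explicitly for $\SB^2$. The construction
leads to the symmetrization of $\dlog(a+bz)\wedge\dlog z$ under
$z\mapsto1/z$. With $w=z+1/z$, it equals
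\[
\frac{(a\,db-b\,da)\wedge dw}{a^2+abw+b^2}.
\]
There is no pole along the branch locus $w=\pm2$.
\end{remark}

For a compact space $Y$, let $\CC(Y)$ be the ring of continuous complex
functions on $Y$. We use the following standard properties of the comparison
maps $\gamma_n\colon K_n(\CC(Y))\to K^{-n}(Y)$, $n\geq1$,
cf.~\cite{Kar,Lod,Ros}. They are induced by the identity map from
$\GL(\CC(Y))$ with the discrete topology to the same group with its usual
topology. They are natural in $Y$ and compatible with products. In particular,
$\gamma_1$ sends an invertible matrix to its homotopy class.

Each $T$ in $\TC$ is an increasing union of the compact sets
\[
T_R=\{w\mid |w|\leq R,\ |q(w)|\geq1/R\},
\]
which are deformation retracts of $T$ for large $R$ by semialgebraic
triviality \cite[Section~9.3]{BCR}. For $y$ in $K_n(\OC(T))$, the compatible
classes $\ch\gamma_n(y|_{T_R})$ thus define a class $\rho(y)$ on $T$. If $Y$
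is compact and $\varphi\colon Y\to T$ is continuous, then
\begin{equation}\label{eq-4}
\varphi^*\rho(y)=\ch\gamma_n(\varphi^*y).
\end{equation}
In this way the functor $F_n(T)=K_n(\OC(T))\otimes\Q$ is equipped with natural
maps $\rho$.

\begin{lemma}\label{lem-2-9}
If $1\leq n\leq k$ and $k-n$ is even, then the functor $F_n$ is
$k$-admissible.
\end{lemma}

\begin{proof}
The integer $l=k-n+1$ is odd. Choose $r$ large, and compose a map
$(\SB^1)^l\to\SB^l$ of degree $1$ with a generator of $\pi_l(\GL_r(\C))$. The
Chern character of the resulting map $\beta\colon(\SB^1)^l\to\GL_r(\C)$ is a
generator of $H^l((\SB^1)^l;\Z)$. Set
\[
T=(\C\setminus\{0\})^{n-1}\times\GL_r(\C),
\]
and let $y\in K_n(\OC(T))$ be the product of the classes in $K_1(\OC(T))$ of
the first $n-1$ coordinates and of the tautological matrix. Let
$\varphi\colon(\SB^1)^{n-1}\times(\SB^1)^l\to T$ be the product of the
inclusion and $\beta$. By \eqref{eq-4} and multiplicativity,
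$\varphi^*\rho(y)$ generates $H^k((\SB^1)^k;\Z)$. This proves (B).

For (A), set $A=\OC(S)$ and $B=\OC(\sigma^{-1}(S))$. Then $B$ is the universal
splitting algebra over $A$ of the polynomial $P(t)=\prod_j(t-z_j)$, and it is
a free $A$-module of rank $D!$. Let $\sigma_*\colon K_n(B)\to K_n(A)$ be the
transfer. The composite $\sigma^*\sigma_*$ is induced by tensoring with the
$B$-bimodule $B\otimes_AB$, which is the splitting algebra of $P$ over the
first factor $B$.

This algebra is free over $B[t]/(P)$. The partial products
$(t-z_1)\cdots(t-z_j)$ generate a chain of ideals in $B[t]/(P)$ with
successive quotients $B[t]/(t-z_j)$. The successive quotients of the induced
chain in $B\otimes_AB$ are the splitting algebras of the polynomials
$P/(t-z_j)$. By induction on the degree, $B\otimes_AB$ has a filtration by
sub-bimodules with one quotient for each $g$ in $\SG_D$, namely $B$ with one of
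its two module structures twisted by $g$. Quillen's additivity theorem
\cite[\S3]{Qui} now gives $\sigma^*\sigma_*=\sum_g g^*$, and we take
$y_0=\sigma_*y$.
\end{proof}

It remains to deduce the theorems of Section~\ref{sec-1}.

\begin{proof}[Proof of Theorem~\ref{th-1-3}]
The set $Y$ is triangulable \cite[Section~9.2]{BCR}. By Theorem~\ref{th-2-6}
and Lemma~\ref{lem-2-7}, there are $T=\{q\neq0\}\subseteq\C^M$, a form
\[
\eta=\sum_jc_j\dlog g_{j1}\wedge\dots\wedge\dlog g_{jk}
\quad\text{in }\Omega^k_{\log}(T),
\]
and a continuous map $\varphi\colon Y\to T$ with
$\varphi^*[\eta]=(2\pi i)^ku$. By the Weierstrass theorem, we can replace
$\varphi$, within its homotopy class, by the restriction of a polynomial map
$\C^N\to\C^M$ with coefficients in $\Q(i)$. After adding a small general
vector of $\Q(i)^M$, we may also assume that the numerators and denominators
of the $g_{jl}$ do not vanish at $\varphi(0)$. Then the
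$f_{jl}=g_{jl}\circ\varphi$ are nonzero rational functions. The form
$\omega=\varphi^*\eta$ has the required expression and class. Its coefficients
have powers of $q\circ\varphi$ as denominators, so it has no pole on $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-1-1}]
For $u$ in $H^k(X;\Q)$, take $\omega$ as in Theorem~\ref{th-1-3}. The real part
of $(2\pi i)^{-k}\omega|_X$ is a closed regular form representing $u$. Real
linear combinations of such forms represent all of $H^k(X;\R)$.

A closed $\CC^\infty$ $k$-form on $X$ can therefore be written as
$\omega_0+d\beta$, where $\omega_0$ is closed and regular. Extend $\beta$ to a
$\CC^\infty$ form on $\R^N$ and approximate it near $X$, in the $\CC^\infty$
topology, by polynomial forms $\beta_\nu$. The forms
$\omega_0+d\beta_\nu|_X$ give the desired approximation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-1-5}]
Set $A=\RC(X,\C)$. We begin by recalling, following \cite{Kar}, why
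$\gamma_n(y)$ is in $K^{-n}_{\geq n}(X)$ for every $y$ in $K_n(A)$. By Thom's
theorem \cite{Tho}, for some integer $a\neq0$ the Hurewicz image of $ay$ in
\[
H_n(B\GL(A)^+;\Z)=H_n(B\GL(A);\Z)
\]
is represented by a map $\Sigma\to B\GL_r(A)$, where $\Sigma$ is a closed
oriented $\CC^\infty$ manifold of dimension $n$. This map determines a
$\CC^\infty$ vector bundle $\xi$ on $\Sigma\times X$. The bundle is trivialized
over sets $U_\alpha\times X$, with transition matrices that are locally
constant along $\Sigma$. By the definition of $\gamma_n$,
\[
a\ch\gamma_n(y)=\pm\int_\Sigma\ch(\xi).
\]
Glue the trivial connections with a partition of unity on $\Sigma$. The
connection matrices then contain no differentials along $\Sigma$, and each
term of the curvature contains at most one. Hence the component of $\ch(\xi)$
of degree $2j$ integrates to zero over $\Sigma$ unless $j\geq n$. In that case
its integral has degree $2j-n\geq n$, as claimed.

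Conversely, let $u$ be in $H^k(X;\Q)$, where $k\geq n$ and $k-n$ is even. By
Theorem~\ref{th-2-6} and Lemma~\ref{lem-2-9}, we have $u=\varphi^*\rho(y)$ for
some $y$ in $F_n(T)$ and some continuous map $\varphi\colon X\to T$. As before,
we may assume that $\varphi$ is polynomial. It then induces a ring homomorphism
$\OC(T)\to A$, and \eqref{eq-4} shows that $u$ is in the image of
$K_n(A)\otimes\Q$. Since the Chern character is a rational isomorphism, the
image of $\gamma_n$ spans $K^{-n}_{\geq n}(X)\otimes\Q$. The group $K^{-n}(X)$
is finitely generated, so the index is finite.
\end{proof}

\section{Torsion coefficients}\label{sec-3}

The denominators introduced in Section~\ref{sec-2} prevent our argument from
working with finite coefficients. In fact the conclusion is then false.

\begin{proposition}\label{prop-3-1}
There exist a nonsingular algebraic set $X\subseteq\R^N$, diffeomorphic to the
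Klein bottle, and a class $w$ in $H^1(X;\Z/2)$ with the following property. If
$V$ is the Zariski closure of $X$ in $\C^N$ and $p$ is any polynomial with no
zero on $X$, then $w$ does not extend to $V\setminus p^{-1}(0)$.
\end{proposition}

\begin{proof}
Bochnak and Kucharz \cite{BK} proved that regular maps into $\SB^2$ are dense
among the $\CC^\infty$ maps for all algebraic models of a closed connected
surface if and only if the surface is nonorientable of odd genus. Hence some
model $X$ of the Klein bottle admits a $\CC^\infty$ map into
$\SB^2=\mathbb{P}^1(\C)$ that is not a limit of regular maps. Such a map is a
limit of regular maps precisely when the pullback of the tautological
$\C$-line bundle is isomorphic to an algebraic bundle
\cite[Theorem~13.3.1]{BCR}. As $H^2(X;\Z)\cong\Z/2$, it follows that the unique
nontrivial topological $\C$-line bundle on $X$ is not isomorphic to an
algebraic one.

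Choose $w$ with $w^2\neq0$, and let $\lambda$ be the real line bundle with
$w_1(\lambda)=w$. The bundle $\C\otimes\lambda$ is nontrivial, since its first
Chern class reduces to $w^2$ modulo $2$. Suppose that $w$ extends to
$U=V\setminus p^{-1}(0)$. By the Riemann existence theorem, the corresponding
double covering of $U$ is algebraic. Its anti-invariant functions form an
invertible module over the coordinate ring of $U$. Extending scalars to
$\RC(X,\C)$, we obtain an algebraic $\C$-line bundle on $X$ that is
topologically isomorphic to $\C\otimes\lambda$. This is a contradiction.
\end{proof}

\end{document}
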